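\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cd}{\operatorname{cd}}

\title{On the absolute profinite rigidity of surface groups and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Surface groups and finitely generated free groups are determined by their profinite completions among all finitely generated, residually finite groups. This answers a question of Remeslennikov. We also deduce the same rigidity for every lattice in $\mathrm{PSL}_2(\R)$, and prove Baumslag's parafree conjecture.
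\end{abstract}

The profinite completion $\widehat G$ of a finitely generated group $G$ carries the same information as the list of finite quotients of $G$. A finitely generated, residually finite group $\Pi$ is \emph{absolutely profinitely rigid} if every finitely generated, residually finite group $G$ with $\widehat G\cong\widehat\Pi$ is isomorphic to $\Pi$. The basic test case was proposed by Remeslennikov \cite[Question 15]{NRR}.

\begin{question}[Remeslennikov]\label{qu: R}
Is every finitely generated free group absolutely profinitely rigid?
\end{question}

The corresponding question for the fundamental groups of closed surfaces has also been open. Bridson, McReynolds, Reid and Spitler found the first absolutely profinitely rigid groups that contain non-abelian free subgroups \cite{BMRS}. Their method needs groups with very few representations, so it does not reach free groups or surface groups.

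For these groups, the known rigidity theorems all restrict the competitor $G$. Bridson, Conder and Reid treated lattices in connected Lie groups \cite{BCR}. Wilton treated limit groups, first when $\Pi$ is free \cite{Wil18} and then when $\Pi$ is a surface group \cite{Wil21}. Morales extended both results to residually free groups \cite{Mor}; see also \cite{FM,AF}. The closest results to ours are the following two, and we shall use both. In each, $G$ is finitely generated and residually finite, and $\widehat G\cong\widehat\Pi$.
\begin{itemize}
\item[(A)] (Jaikin-Zapirain \cite{Jai}.) If $\Pi$ is a free group or a closed hyperbolic surface group, then $G$ is residually-$p$ for every prime $p$, and $G$ is RFRS.
\item[(B)] (Jaikin-Zapirain--Morales \cite{JM}.) If $\Pi$ is a closed hyperbolic surface group, $\cd G=2$ and the $L^2$-Betti number $b_2^{(2)}(G)$ vanishes, then $G\cong\Pi$.
\end{itemize}
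Here $G$ is \emph{RFRS} if it has a chain $G=G_0\geq G_1\geq\cdots$ of normal subgroups of finite index, with trivial intersection, such that each map $G_n\to G_n/G_{n+1}$ factors through a torsion-free abelian group. Such groups are torsion-free. The analogue of (B) for free groups is left open in \cite{JM}.

Our main theorem removes every restriction on $G$, in both cases.

\begin{theorem}\label{thm: main}
Let $\Pi$ be the fundamental group of a closed surface, or a finitely generated free group. If $G$ is finitely generated and residually finite, and $\widehat G\cong\widehat\Pi$, then $G\cong\Pi$.
\end{theorem}

There are two new ingredients. The first gives structure to a group that is not even known to be finitely presented.

\begin{theorem}\label{thm: kernel}
Let $G$ be a non-trivial, finitely generated RFRS group. There are a subgroup $H$ of finite index and an epimorphism $\phi:H\to\Z$ such that
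\[
\ker\phi=B*F\,,
\]
where $B$ is finitely generated and $F$ is free. The subgroup $H$ may be taken from any given RFRS chain.
\end{theorem}

When $b_1^{(2)}(G)=0$, Kielak proved that the kernel can be made finitely generated \cite{Kie}, and our proof rests on his. Kielak--Linton \cite{KL} and Fisher \cite{Fis} obtained free kernels when $\cd_\Q G\leq2$ and $b_2^{(2)}(G)=0$; see also Linton's appendix to \cite{FLS}.

The second ingredient is needed only for free groups. It replaces the surface subgroups of \cite{Wil18} by homology classes, which can be found in much greater generality.

\begin{theorem}\label{thm: homology}
Let $G$ be a hyperbolic, virtually compact special group that is not virtually free, and let $p$ be a prime. Then $H_2(K;\F_p)\neq0$ for some subgroup $K$ of finite index in $G$.
\end{theorem}

We first deduce Theorem \ref{thm: main}, with the help of a lemma. Throughout, the free kernel of a \emph{free-by-cyclic} group may have infinite rank.

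\begin{lemma}\label{lem: pro-p}
Let $H$ be finitely generated and residually-$p$, with the same pro-$p$ completion as a free group or a closed orientable hyperbolic surface group. Let $N$ be the kernel of an epimorphism $\phi:H\to\Z$.
\begin{itemize}
\item[(i)] If $B\leq N$ is finitely generated and $tBt^{-1}\leq B$ for some $t\in H\smallsetminus N$, then $B=1$.
\item[(ii)] If $N$ is the free product of a finitely generated group and a free group, then $N$ is free.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), let $\overline B$ and $R$ be the closures of $B$ and $\langle B,t\rangle$ in the pro-$p$ completion $P$ of $H$. A closed subgroup of a profinite group is never conjugate to a proper subgroup of itself, so $\overline B$ is normal in $R$. Since $\phi$ extends to a map $P\to\Z_p$, we have $R/\overline B\cong\Z_p$. Hence $R$ has open subgroups of arbitrarily large index with a bounded number of generators.

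Closed subgroups of free pro-$p$ groups are free, as are closed subgroups of infinite index in pro-$p$ surface groups \cite[\S I.4.2 and Exercise 5(b) on p.\ 44]{Ser}. So $R$ is a free pro-$p$ group or the pro-$p$ completion of a hyperbolic surface group. In such a group, the rank of an open subgroup grows linearly with its index, unless the group is $\Z_p$. Therefore $R\cong\Z_p$ and $\overline B=1$.

For (ii), Grushko's theorem gives $N=B_1*\dots*B_k*F'$, where $F'$ is free and the $B_i$ are finitely generated, freely indecomposable and not cyclic. By Kurosh's theorem, every automorphism of $N$ permutes the conjugacy classes of the $B_i$. If $k>0$, it follows that some $t\in H\smallsetminus N$ normalises $B_1$, contrary to (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The case where $\Pi$ is abelian is elementary. If $\Pi$ is the Klein bottle group then $\widehat\Pi$ is torsion-free, so $G$ is torsion-free, non-abelian and contains $\Z^2$ with index two, whence $G\cong\Pi$. We may therefore take $\Pi$ to be a non-abelian free group or a hyperbolic surface group.

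The subgroups of finite index in $G$ correspond to those of $\Pi$, and corresponding subgroups have isomorphic profinite completions. Thus (A) applies to all of them. In particular, $G$ is torsion-free. Apply Theorem \ref{thm: kernel} to $G$ or, if the surface is non-orientable, to the subgroup that corresponds to its orientation cover. The resulting subgroup $H$ satisfies the hypotheses of Lemma \ref{lem: pro-p}, so $N=\ker\phi$ is free and $H=N\rtimes\Z$ is free-by-cyclic.

Suppose that $\Pi$ is a surface group. Free-by-cyclic groups have cohomological dimension at most two and vanishing second $L^2$-Betti number (see \cite{KL,Fis}). Hence $b_2^{(2)}(G)=0$, and $\cd G\leq2$ by Serre's theorem on torsion-free finite extensions. Since $\widehat\Pi$ is not a free profinite group, $G$ is not free, so $\cd G=2$ by Stallings' theorem \cite{Sta}. Now (B) gives $G\cong\Pi$.

Suppose that $\Pi$ is free. Linton proved that a finitely generated group $N\rtimes_\psi\Z$, with $N$ free of infinite rank, is hyperbolic and locally quasiconvex provided that no power $\psi^m$ with $m\geq1$ carries a non-trivial, finitely generated free factor of $N$ into a conjugate of itself \cite[Corollary 1.2]{Lin}. Since $N\neq1$, Lemma \ref{lem: pro-p}(i) shows that $H$ meets these conditions. Moreover, $H$ is an HNN extension of a finitely generated free group over a finitely generated subgroup \cite{FH,Lin}. The edge group is quasiconvex, so $H$ is virtually compact special by Wise's quasiconvex hierarchy theorem \cite[Theorem 13.3]{Wis}.

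Virtually compact special groups are good in the sense of Serre \cite{Sch}. So, for every subgroup $K$ of finite index in $H$,
\[
H^2(K;\F_2)\cong H^2(\widehat K;\F_2)=0\,,
\]
because $\widehat K$ is a free profinite group. By Theorem \ref{thm: homology}, $H$ is virtually free. Since $G$ is torsion-free, it is free \cite{Sta}, and abelianising shows that it has the same rank as $\Pi$.
\end{proof}

We turn to Theorem \ref{thm: kernel}. For a RFRS group $G$, let $\D(G)$ be the Linnell skew field, that is, the division closure of $\Q G$ in the algebra of affiliated operators \cite{Linn,Kie}. For $N\leq G$, it contains $\D(N)$, and representatives of distinct cosets $Ng$ are left linearly independent over $\D(N)$. For $\phi:H\to\Z$, the \emph{Novikov ring} $\widehat{\Q H}^{\phi}$ consists of the formal sums $\sum a_hh$ whose support meets each set $\{\phi\leq c\}$ in a finite set. We need the degree-zero case of \cite[Theorem 5.2]{Kie}.
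\begin{itemize}
\item[(C)] (Kielak.) Let $G$ be non-trivial, finitely generated and RFRS, and let $M$ be a finitely generated $\Q G$-module with $\D(G)\otimes_{\Q G}M=0$. There are a subgroup $H$ of finite index and an epimorphism $\phi:H\to\Z$ such that
\[
\widehat{\Q H}^{\phi}\otimes_{\Q H}M=\widehat{\Q H}^{-\phi}\otimes_{\Q H}M=0\,.
\]
\end{itemize}
Kielak's proof takes $H$ from a given RFRS chain. (This refinement was not used above.) In the argument that follows, linear independence over $\D(G)$ is converted into a free product, in the spirit of the Freiheitssatz of Peterson and Thom \cite{PT}.

\begin{proof}[Proof of Theorem \ref{thm: kernel}]
Let $X$ be the Cayley graph of $G$ with respect to a finite generating set $S$. The module $C_1(X)$ of rational 1-chains is a free left $\Q G$-module, with a basis of edges $e_s$ for $s\in S$. Let $Z_1(X)$ be the submodule of cycles. The left $\D(G)$-vector space
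\[
V=\D(G)\otimes_{\Q G}\big(C_1(X)/Z_1(X)\big)
\]
is spanned by the images $v_s$ of the $e_s$. Choose $S_0\subseteq S$ so that $\{v_s\}_{s\in S_0}$ is a basis. Let $X_0\subseteq X$ consist of all the vertices, together with the edges labelled by $S_0$. Then
\[
M=C_1(X)/\big(C_1(X_0)+Z_1(X)\big)
\]
satisfies $\D(G)\otimes_{\Q G}M=0$. Let $H$ and $\phi$ be given by (C), and put $N=\ker\phi$.

The usual truncation argument shows that $M$ is finitely generated over $\Q N$. Indeed, let $m_1,\dots,m_r$ generate $M$ over $\Q H$, and let $M_j$ be the span of the elements $hm_i$ with $\phi(h)=j$. Each $M_j$ is a finitely generated $\Q N$-module. Since $\widehat{\Q H}^{\phi}\otimes M=0$, each basis vector of $(\Q H)^r$ is a finite combination of relations among the $m_i$, with coefficients in the Novikov ring. Truncating these coefficients far enough out gives a relation that expresses $m_i$ as an element of $\sum_{j>0}M_j$. The same applies to $-\phi$. After translating by $H$, we find a constant $c$ such that
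\[
M_j\subseteq M_{j+1}+\dots+M_{j+c}\quad\text{and}\quad M_j\subseteq M_{j-1}+\dots+M_{j-c}
\]
for all $j$. By induction, $M=M_1+\dots+M_c$.

We can therefore add finitely many $N$-orbits of edges to $X_0$ to obtain a subgraph $X_1$ with $C_1(X)=C_1(X_1)+Z_1(X)$. The two endpoints of any edge of $X$ are then homologous in $X_1$, so $X_1$ is connected.

Let $E$ be a set of representatives for the $N$-orbits of edges of $X_1$. All but finitely many of them lie in $X_0$, and the images of these in $V$ are the vectors $gv_s$, where $s\in S_0$ and, for each $s$, the element $g$ runs over representatives of the cosets $Ng$. These vectors are linearly independent over $\D(N)$. Hence the space of $\D(N)$-linear relations among the images of the elements of $E$ is finite-dimensional, and so there is a finite subset $E'\subseteq E$ that supports every relation.

A cycle in $X_1$ has the form $\sum_{e\in E}\lambda_ee$ with $\lambda_e\in\Q N$. It maps to zero in $V$, so $\lambda_e=0$ for $e\notin E'$. Thus every embedded circle in $X_1$ lies in the subgraph $X_2$ formed by the vertices and the edges of $NE'$. Collapsing each component of $X_2$ to a point turns $X_1$ into a tree, on which $N$ acts with trivial edge stabilisers. The graph $N\backslash X_2$ has finitely many edges. Therefore the vertex stabilisers are finitely generated, and they are trivial outside finitely many orbits. The theorem follows by Bass--Serre theory.
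\end{proof}

It remains to prove Theorem \ref{thm: homology}. We shall reduce to a graph of free groups, and build a 2-cycle in a finite cover by gluing together pieces that lie over the vertex spaces. As in \cite{Agol,Wil18}, we need the pieces to occur in the right numbers to match up. Here that comes from linearity: a surjective linear map of finite vector spaces is \emph{uniform}, meaning that all its fibres have the same cardinality.

The first lemma is a linear version of the standard construction of periodic points in subshifts over free groups (cf.\ \cite{Pia}). Suppose that a free group $A$ acts freely and cocompactly on a locally finite tree $T$. Let $I$ be an $A$-set, let $(T_i)_{i\in I}$ be an equivariant, locally finite family of non-empty subtrees, and let $(U_i)_{i\in I}$ be an equivariant family of finite $\F_p$-vector spaces. For a vertex or edge $x$, write $I_x=\{i: x\subseteq T_i\}$.

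\begin{lemma}\label{lem: periodic}
Let $Y\leq\prod_{i\in I}U_i$ be an $A$-invariant subspace defined by linear equations, each of which involves only the indices in $I_v$ for some vertex $v$. Let $Y_x$ be the image of $Y$ in $\prod_{i\in I_x}U_i$. There are a non-empty finite $A$-set $\Omega$ and an equivariant map $\Omega\to Y$ such that $\Omega\to Y_v$ is uniform for every vertex $v$.
\end{lemma}
\begin{proof}
Let $n$ be a common multiple of the numbers $|Y_x|$, and put $\Omega_x=Y_x\times\{1,\dots,n/|Y_x|\}$. If $v$ is an endpoint of an edge $\epsilon$, then $Y_v\to Y_\epsilon$ is linear and surjective, so it lifts to a bijection $\Omega_v\to\Omega_\epsilon$. Since $A$ acts freely, these bijections can be chosen equivariantly. Let $\Omega$ be the $A$-set of families $(\omega_x)\in\prod_x\Omega_x$ that are compatible with them. Because $T$ is a tree, each projection $\Omega\to\Omega_x$ is a bijection. Because each $T_i$ is connected, an element of $\Omega$ determines an element of $\prod_iU_i$. This restricts to an element of $Y_v$ at each vertex $v$, and so lies in $Y$.
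\end{proof}

Next, let $A$ be a non-trivial, finitely generated free group, and let $\mathcal C$ be a finite family of non-trivial, finitely generated subgroups. Adapting the language of \cite{Wil18}, a \emph{graph pair} for $(A,\mathcal C)$ is an immersion $\Lambda\to\Gamma$ of finite graphs, without loops or vertices of valence less than two, such that $\Gamma$ is connected, $\pi_1\Gamma$ is identified with $A$, and the components of $\Lambda$ represent the members of $\mathcal C$ up to conjugacy. Graph pairs exist, by taking cores of covering spaces. Call $(A,\mathcal C)$ \emph{thick} if, in every graph pair, each edge of $\Gamma$ has at least two preimages.

The next lemma is a variant of Whitehead's cut-vertex lemma. Its conclusion resembles the link condition of Brady and Meier \cite{BM}.

\begin{lemma}\label{lem: Whitehead}
If $(A,\mathcal C)$ is thick, then it has a graph pair with the following property. Let $\epsilon$ be an edge at a vertex $v$ of $\Gamma$, and let $v_0\in\Lambda$ be a vertex over $v$ that meets an edge over $\epsilon$. Whenever the edges at $v$ other than $\epsilon$ are partitioned into non-empty sets $P_1$ and $P_2$, some vertex over $v$ other than $v_0$ meets edges over both $P_1$ and $P_2$.
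\end{lemma}
\begin{proof}
By thickness, the integer $|E(\Lambda)|-2|E(\Gamma)|$ is non-negative. Choose a graph pair that minimises it, and suppose that the property fails for $v,\epsilon,v_0,P_1,P_2$.

Unfold $\Gamma$ as follows. Replace $v$ by two vertices $v_1,v_2$, attach the edges of $P_j$ to $v_j$, and replace $\epsilon$ by two edges $\epsilon_j$ that join $v_j$ to the other endpoint of $\epsilon$. The new graph $\Gamma'$ has one more edge than $\Gamma$, and the fold $\Gamma'\to\Gamma$ is a homotopy equivalence.

Each vertex of $\Lambda$ over $v$, except perhaps $v_0$, meets edges over exactly one $P_j$. Send it to $v_j$, and send its edge over $\epsilon$, if it has one, to $\epsilon_j$. If $v_0$ meets edges over only one $P_j$, treat it in the same way. Otherwise, first unfold $\Lambda$ at $v_0$ just as we unfolded $\Gamma$, which adds one edge. The result is a graph pair $\Lambda'\to\Gamma'$ for which $|E(\Lambda')|-2|E(\Gamma')|$ is smaller by one or two, a contradiction.
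\end{proof}

A \emph{flow} on a locally finite tree is a cellular 1-cycle with coefficients in $\F_p$, whose support may be infinite. If $C$ acts freely and cocompactly on the tree, the flows form a $C$-module $Z(C)$. This is the first locally finite homology of the tree. It is invariant under proper homotopy equivalence, so it depends only on $C$.

Suppose that $(A,\mathcal C)$ is thick and that the family $\mathcal C$ is malnormal. Fix a graph pair as in Lemma \ref{lem: Whitehead}, and let $T$ be the universal cover of $\Gamma$. The elevations of the components of $\Lambda$ form a locally finite family of subtrees $T_i$ without leaves, indexed by $I=\coprod_{C\in\mathcal C}A/C$. By malnormality, there is an integer $\kappa\geq1$ such that
\[
\operatorname{diam}(T_i\cap T_j)\leq\kappa\quad\text{whenever }i\neq j\,.
\]
Given finite submodules $U(C)\leq Z(C)$ for $C\in\mathcal C$, translation gives a space $U_i$ of flows on $T_i$ for every $i\in I$. Regarding these as flows on $T$, set
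\[
Y=\Big\{(u_i)\in\prod_{i\in I}U_i\ :\ \sum_{i\in I}u_i=0\Big\}\,.
\]

\begin{lemma}\label{lem: flows}
There are non-zero finite submodules $U^0(C)\leq Z(C)$ with the following property. For any finite submodules $U(C)\geq U^0(C)$, there are a non-empty finite $A$-set $\Omega$ and an equivariant map $\Omega\to Y$ such that $\Omega\to U_i$ is uniform for every $i\in I$.
\end{lemma}
\begin{proof}
To define $U^0(C)$, apply Lemma \ref{lem: periodic} to the space of flows on the minimal subtree of $C$ in $T$. The indices are the edges of that subtree, each with its one-dimensional space of chains and its $(\kappa+1)$-neighbourhood. Let $U^0(C)$ be the span of the image of the resulting finite $C$-set. For any $U(C)\geq U^0(C)$, we then have:
\begin{itemize}
\item[$(*)$] given a flow on $T_i$ and a vertex of $T_i$, some element of $U_i$ agrees with that flow on all edges within distance $\kappa+1$ of that vertex.
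\end{itemize}
In particular $U^0(C)\neq0$.

The space $Y$ is defined by one equation for each edge of $T$, so Lemma \ref{lem: periodic} applies to it. It therefore suffices to show that each projection $Y\to U_{i_0}$ is surjective. Fix $u_{i_0}\in U_{i_0}$. We construct the other $u_i$ by working outwards from the midpoint $o$ of an edge $\epsilon_0$ of $T_{i_0}$. By thickness, $\epsilon_0$ lies in a second subtree, so we can choose values $u_i(\epsilon_0)$, for $i\in I_{\epsilon_0}\smallsetminus\{i_0\}$, with $\sum_iu_i(\epsilon_0)=0$.

Say that $i\in I_v$ is \emph{frozen} at the vertex $v$ if $i=i_0$ or
\[
d(o,v)>d(o,T_i)+\kappa\,.
\]
If $i\neq i_0$ is frozen at $v$, then $T_i$ contains a terminal segment of $[o,v]$ of length greater than $\kappa$. If $i_0$ is frozen at $v$, then $T_{i_0}$ contains all of $[o,v]$. By the choice of $\kappa$, at most one index is frozen at $v$, and its subtree contains the edge $\epsilon$ at $v$ that points towards $o$.

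We treat the vertices $v$ in order of their distance from $o$. When we reach $v$, the values $u_i(\epsilon)$ will be known and will sum to zero, and the whole flow of the frozen index will have been chosen. Call this flow $u_*$, and put $u_*=0$ if no index is frozen. Orient $\epsilon$ towards $v$ and the other edges $\eta$ at $v$ away from $v$. We seek values $u_i(\eta)$, for $i\in I_v$ unfrozen and $\eta\subseteq T_i$, such that
\[
\sum_\eta u_i(\eta)=u_i(\epsilon)\quad\text{for each unfrozen }i,\qquad
\sum_{i\text{ unfrozen}}u_i(\eta)=-u_*(\eta)\quad\text{for each }\eta\,.
\]
Here $u_i$ is zero on edges outside $T_i$.

Consider the bipartite graph whose vertices are the unfrozen $i\in I_v$ and the edges $\eta$, with $i$ joined to $\eta$ if $\eta\subseteq T_i$. Every such $i$ is joined to some $\eta$. The graph is therefore connected, by Lemma \ref{lem: Whitehead}, where $v_0$ corresponds to the frozen index, or to any index in $I_\epsilon$ if none is frozen. We are asking for weights on the edges of this graph with a prescribed sum at each vertex. On a connected bipartite graph, such weights exist as long as the prescribed sums have the same total on the two sides. They do, since
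\[
\sum_{i\text{ unfrozen}}u_i(\epsilon)=-u_*(\epsilon)=-\sum_\eta u_*(\eta)\,.
\]

For $i\neq i_0$, consider the moment when we have treated all the vertices of $T_i$ at which $i$ is unfrozen. The values of $u_i$ chosen so far have zero boundary at these vertices, and so they extend to a flow on $T_i$, which has no leaves. They lie on edges within distance $\kappa+1$ of a vertex of $T_i$ closest to $o$. By $(*)$, they extend to an element of $U_i$. We take this element as $u_i$, and use it at all the remaining vertices of $T_i$, where $i$ is frozen.

The process defines $u_i\in U_i$ for all $i$, with $\sum_iu_i=0$ on every edge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: homology}]
After passing to a subgroup of finite index, we may assume two things. First, $G$ is compact special, so its quasiconvex subgroups are separable and are virtual retracts \cite{HW}. Second, $G$ is built from trivial groups by finitely many amalgamated products and HNN extensions, each over a subgroup that is malnormal and quasiconvex in the resulting group \cite{Wis,AGM}. All the groups in this hierarchy are quasiconvex in $G$.

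Call a finite connected graph of finitely generated free groups \emph{admissible} if its fundamental group is not free, this group and the vertex groups are quasiconvex subgroups of $G$, and distinct edges of the Bass--Serre tree have stabilisers that intersect trivially. Since $G$ is not free, a lowest non-free group in the hierarchy provides an admissible graph of groups with one edge. Define the complexity to be the sum of $\max(2\operatorname{rk}F-1,0)$ over all vertex and edge groups $F$. Choose an admissible graph of groups of least complexity and, subject to that, with fewest edges. Let $G_0$ be its fundamental group. Write $A_v$ for the vertex groups, $C_e=C_{\bar e}$ for the edge groups, and $\mathcal C_v$ for the malnormal family in $A_v$ indexed by the oriented edges $e$ with origin $v$.

There is at least one edge. No edge group is trivial, since otherwise we could delete that edge and retain a component with non-free fundamental group.

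We claim that each $(A_v,\mathcal C_v)$ is thick. The argument is a standard unfolding (cf.\ \cite{DF}). Suppose that an edge $\epsilon$ of a graph pair $\Lambda\to\Gamma$ for $(A_v,\mathcal C_v)$ has at most one preimage. Form a graph of spaces with $\Gamma$ as the vertex space at $v$, whose attaching maps at $v$ factor through the respective components of $\Lambda$. If $\epsilon$ has no preimage, regard it as a new edge of the graph of spaces, with trivial edge group. If it has one preimage $\epsilon'$, use the component $\Lambda'$ of $\Lambda$ that contains $\epsilon'$ as the corresponding edge space. Then $\epsilon$ is a free face of the square $\epsilon'\times[0,1]$, and we collapse this square.

In either case we obtain a new graph of spaces with fundamental group $G_0$ and $\pi_1$-injective attaching maps. The vertex space $\Gamma$ has been cut along $\epsilon$ and, in the second case, the edge space $\Lambda'$ has been cut along $\epsilon'$. Deleting an open edge from a graph without leaves strictly decreases its contribution to the complexity. The new vertex groups are free factors of the old ones, so they are quasiconvex. In the universal cover, each new edge space either has trivial stabiliser or is a piece of an old edge space. Distinct pieces of one old edge space are separated by an edge of a tree on which the old edge group acts freely, so their stabilisers intersect trivially. The new graph of groups is thus admissible, and this contradiction proves the claim.

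Lemma \ref{lem: flows} now provides two finite submodules of each $Z(C_e)$, one from each end of $e$. Let $U_e=U_{\bar e}\neq0$ be their sum. For each $v$, the lemma gives a finite $A_v$-set $\Omega_v$ and an equivariant map from $\Omega_v$ to the corresponding space $Y$. Its coordinates include uniform, $C_e$-equivariant maps
\[
\mu_e:\Omega_v\to U_e\,,
\]
one for each $e$ with origin $v$.

By separability, there is a finite quotient $G_0\to Q$ whose kernel meets each $A_v$ in a subgroup that acts trivially on $\Omega_v$. Replace $\Omega_v$ by several copies of the diagonal $A_v$-set $\Omega_v\times Q$, so that all the $\Omega_v$ have the same cardinality. The maps $\mu_e$ remain uniform. If $e$ runs from $v$ to $w$, then the finite group $Q_e=C_e/\ker(C_e\to Q)$ now acts freely on both $\Omega_v$ and $\Omega_w$. For $u\in U_e$, the sets $\mu_e^{-1}(u)$ and $\mu_{\bar e}^{-1}(-u)$ have the same cardinality, and the stabiliser of $u$ in $Q_e$ acts freely on both. They are therefore isomorphic as sets with an action of this stabiliser. Choosing one isomorphism for each orbit in $U_e$ and extending equivariantly, we obtain an isomorphism of $C_e$-sets
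\[
\theta_e:\Omega_v\to\Omega_w\quad\text{with}\quad\mu_{\bar e}\circ\theta_e=-\mu_e\,.
\]
We do this for one orientation of each edge, and put $\theta_{\bar e}=\theta_e^{-1}$.

Let $W$ be an aspherical graph of spaces for $G_0$, whose vertex and edge spaces are finite graphs. The sets $\Omega_v$ define finite covers of the vertex spaces, and the $\theta_e$ glue them into a finite cover $W'\to W$. A $C_e$-equivariant map $\Omega_v\to Z(C_e)$ is the same thing as a 1-cycle in the preimage of the edge space of $e$. So each $\mu_e$ defines a first homology class $z_e$ of that preimage, with $z_{\bar e}=-z_e$, and $z_e\neq0$ because $U_e\neq0$. The equation $\sum_iu_i=0$ that defines $Y$ says that the images of the $z_e$, over all $e$ with origin $v$, sum to zero in the homology of the preimage of the vertex space of $v$. By the Mayer--Vietoris sequence, $H_2(W';\F_p)\neq0$.

Hence some subgroup $G_1$ of finite index in $G_0$ has $H_2(G_1;\F_p)\neq0$. Being quasiconvex, $G_1$ is a retract of a subgroup $K$ of finite index in $G$, and $H_2(G_1;\F_p)$ injects into $H_2(K;\F_p)$.
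\end{proof}

Torsion can also be allowed. The next corollary extends the rigidity of certain triangle groups, due to Bridson, McReynolds, Reid and Spitler \cite{BMRS2}, to all Fuchsian lattices.

\begin{corollary}\label{cor: Fuchsian}
Every lattice in $\mathrm{PSL}_2(\R)$ is absolutely profinitely rigid.
\end{corollary}
\begin{proof}
Let $\Pi$ be such a lattice, and let $G$ be finitely generated and residually finite with $\widehat G\cong\widehat\Pi$. These lattices are distinguished from one another by their profinite completions \cite{BCR}, so it is enough to show that $G$ is isomorphic to one of them. Let $\Pi_0$ be a torsion-free normal subgroup of finite index, and let $G_0\leq G$ correspond to it. By Theorem \ref{thm: main}, $G_0\cong\Pi_0$.

If $\Pi$ is cocompact, then $\Pi/\Pi_0$ acts faithfully on $H_1(\Pi_0;\Z)$ and trivially on $H^2(\Pi_0;\F_3)$. Surface groups are good, so both facts can be read from the profinite completion, and they hold for the action of $G/G_0$ too. Hence $G/G_0$ embeds in the orientation-preserving mapping class group, and $G$ is its preimage in $\mathrm{Aut}(G_0)$. By Kerckhoff's realisation theorem \cite{Ker}, $G$ is a cocompact Fuchsian group.

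Otherwise, $\Pi$ is a free product of cyclic groups. Every non-trivial finite subgroup of $\widehat\Pi$ then lies, together with its normaliser, in a conjugate of a finite factor \cite{HR}. So the non-trivial finite subgroups of $G$ are cyclic and have finite normalisers. Write the virtually free group $G$ as a finite graph of finite groups with as few edges as possible. Each edge, with its endpoints, carries an infinite subgroup. This subgroup normalises the edge group, since the vertex groups are cyclic, so the edge groups are trivial. Thus $G$ is a free product of cyclic groups. It is not virtually cyclic, so it is isomorphic to a lattice in $\mathrm{PSL}_2(\R)$.
\end{proof}

Question \ref{qu: R} has a nilpotent relative. A group is \emph{parafree} if it is residually nilpotent and has the same lower central quotients as a free group. Baumslag showed that such groups need not be free, and asked whether the finitely generated ones are finitely presented, of cohomological dimension at most two, and have trivial second homology \cite{Bau}. The last assertion is known as the parafree conjecture.

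\begin{corollary}\label{cor: parafree}
Every finitely generated parafree group $G$ is virtually free-by-cyclic. It is finitely presented, $\cd G\leq2$, and $H_2(G;\Z)=0$.
\end{corollary}
\begin{proof}
We may assume that $G\neq1$. It is residually torsion-free nilpotent, hence residually-$p$, and its pro-$p$ completion is free. Put $G_0=G$ and $G_{n+1}=[G_n,G_n]G_n^p$. Each $G_n$ is residually-$p$ with free pro-$p$ completion. In particular $H_1(G_n;\Z)$ has no $p$-torsion, so $(G_n)$ is a RFRS chain. By Theorem \ref{thm: kernel} and Lemma \ref{lem: pro-p}, some $G_n$ is free-by-cyclic. Hence $G$ is coherent \cite{FH}, and $\cd G\leq2$ because $G$ is torsion-free. Finally, Fisher, Linton and S\'anchez-Peralta showed that a finitely generated, coherent parafree group of cohomological dimension at most two has trivial second homology \cite{FLS}.
\end{proof}

\begin{remark}\label{rem: soluble}
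Statements (A) and (B) are proved in \cite{Jai,JM} for groups that are residually finite soluble and have the same finite soluble quotients as $\Pi$. For such a group, the proof of Corollary \ref{cor: parafree} provides a free-by-cyclic subgroup of finite index, after passing to the orientation cover if necessary. So closed hyperbolic surface groups are determined by their finite soluble quotients among all finitely generated, residually finite soluble groups.
\end{remark}

\begin{remark}\label{rem: limits}
The classes constructed in Theorem \ref{thm: homology} are not claimed to come from surface subgroups. Nor do we address the other question raised in \cite{Wil21}, which asks whether the automorphism orbit of every word in a free group is separable.
\end{remark}

\end{document}
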